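\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newenvironment{stat}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}

\begin{document}

\title[Normal forms for vanishing Bishop invariant]{Convergence and divergence of normal forms at complex tangents with vanishing Bishop invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Moser and Webster obtained a convergent normal form for a real-analytic $n$-manifold in $\C^n$ at an elliptic complex tangent with nonzero Bishop invariant. For surfaces with vanishing Bishop invariant, Moser (1985) and Huang and Yin (2009) constructed formal normal forms and left their convergence open. We answer both questions: Moser's form can always be reached by a biholomorphism, whereas the Huang--Yin form diverges in general. We construct a different normal form, which converges in every dimension and gives the complete holomorphic classification whenever the Moser invariant is finite (Theorem~1.8). In that case formal equivalence implies biholomorphic equivalence. Finally, we show that the finiteness is needed: for every $n\geq3$ there are two real-analytic $n$-manifolds in $\C^n$ which are formally, but not holomorphically, equivalent at an elliptic complex tangent.
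\end{abstract}

\maketitle

\begin{center}\small
\begin{tabular}{l}
\textbf{Contents}\\
1. Introduction\\
2. Preliminaries: families of plane curves\\
3. Boundary equations for a curve close to a node\\
4. Convergence of normal forms\\
5. Divergence of the Huang--Yin normal form\\
6. Formal equivalence without holomorphic equivalence
\end{tabular}
\end{center}

\section*{\S1. Introduction}

\subsection*{1.1. Formal and holomorphic equivalence}
Once the equations of a real-analytic submanifold of $\C^n$ have been simplified by formal power series, two questions remain. Does the normal form converge? Are formally equivalent germs biholomorphic?

For Levi nondegenerate hypersurfaces both answers are positive \cite{CM}. The second is positive for all minimal generic submanifolds, by the work of Merker \cite{Me} and of Baouendi, Mir and Rothschild \cite{BMR}, which combines iterated Segre varieties with Artin's approximation theorem. Kossovskiy and Shafikov \cite{KS} showed that minimality cannot be omitted.

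We study the two questions at points where the CR dimension jumps, in the basic case of an $n$-manifold in $\C^n$. See \cite{GS} for a survey of such singularities.

\subsection*{1.2. Elliptic complex tangents}
Let $M\subset\C^n$, $n\geq2$, be a real-analytic submanifold of dimension $n$ such that $T_0M$ contains exactly one complex line. Use coordinates $(z,x,w)\in\C\times\C^{n-2}\times\C$ and put $u=\Re w$. At a nondegenerate complex tangent the equations of $M$ can be written
\[
w=z\bar z+\gamma(z^2+\bar z^2)+O(3),\qquad \Im x=O(3),
\]
where $\gamma\geq0$ is the invariant of Bishop \cite{Bi}. The point is {\sl elliptic} if $\gamma<1/2$. For $0<\gamma<1/2$, Moser and Webster \cite{MW} obtained the convergent normal form
\[
\Im x=\Im w=0,\qquad u=|z|^2+\Gamma(x,u)(z^2+\bar z^2).
\]
They also showed that small divisors can cause divergence when $\gamma>1/2$. Their method uses a pair of involutions of the complexification, and these involutions do not exist when $\gamma=0$.

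From now on $\gamma=0$. For $n\geq4$ this case cannot be removed by perturbation, since it is given by one complex equation on the $(n-2)$-dimensional manifold of complex tangents.

We use the following theorem of Moser \cite{Mo} and Huang and Krantz \cite{HK} for $n=2$, and of Huang \cite{Hu} in general: {\it near an elliptic complex tangent, $M$ lies in a real-analytic generic Levi-flat submanifold of dimension $n+1$}. We may therefore assume that $M\subset\C\times\R^{n-1}$, where $M$ is a graph $u=q(z,\bar z,x)$. After moving the critical point of $q(\cdot,x)$ and its critical value to the origin, we have
\[
M:\quad \Im x=\Im w=0,\quad u=q(z,\bar z,x),\qquad q=|z|^2+O(3),\quad q=O(|z|^2),\tag{1.3}
\]
with $q$ real. The order of vanishing $s\in\{3,4,\dots,\infty\}$ of $q(z,0,0)$ is a formal invariant (Lemma~2.2), called the {\sl Moser invariant}. The case $s=\infty$ has infinite codimension.

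\subsection*{1.4. Earlier results}
For $n=2$, Moser \cite{Mo} reduced $M$ formally to
\[
w=|z|^2+2\Re\varphi(z),\qquad \varphi(z)=z^s+O(z^{s+1}).\tag{1.5}
\]
He proved convergence when $s=\infty$, that is, when $\varphi=0$. The series $\varphi$ is far from unique. For $s<\infty$, Huang and Yin \cite{HY} showed that one can formally achieve
\[
\varphi(z)=z^s+\sum_{k\geq1}\ \sum_{j=2}^{s-1}\varphi_{ks+j}\,z^{ks+j},\tag{1.6}
\]
and that this series is unique up to $z\mapsto\omega z$ with $\omega^s=1$. They also proved that formal equivalences between real-analytic surfaces of this kind converge.

Neither paper decides whether its normal form converges for finite $s$, and to our knowledge both questions have remained open. In particular, it was not known which formal invariants belong to real-analytic surfaces.

\subsection*{1.7. Main result}
Our normal form is polynomial in $z$ and $\bar z$, like that of Moser and Webster.

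\begin{stat}{Theorem 1.8}
Let $n\geq2$, and let $M\subset\C^n$ be a real-analytic $n$-manifold with a complex tangent at $0$ of Bishop invariant zero and Moser invariant $s<\infty$.

{\rm(i)} The germ $(M,0)$ is biholomorphic to
\[
M_a:\quad \Im x=\Im w=0,\qquad u=|z|^2+2\Re\Big(z^s+\sum_{j=2}^{s-1}a_j(x,u)z^j\Big),\tag{1.9}
\]
for some convergent series $a_j\in\C\{x,u\}$ with $a_j(0)=0$.

{\rm(ii)} The formal equivalences from $M_a$ to $M_{a'}$ are exactly the invertible maps
\[
(z,x,w)\mapsto(\omega z,X(x,w),w)
\]
such that $\omega^s=1$, $X$ has real coefficients, $X(0)=0$, and
\[
a_j(x,u)=\omega^j\,a'_j(X(x,u),u),\qquad j=2,\dots,s-1.\tag{1.10}
\]
\end{stat}

Every choice of convergent $a_j$ with $a_j(0)=0$ defines a manifold of this type. For $n=2$ there is no variable $x$. The moduli space of real-analytic surfaces with $\gamma=0$ and invariant $s$ is therefore
\[
\big(u\,\C\{u\}\big)^{s-2}\big/(\mathbb Z/s\mathbb Z).
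\]
In every dimension we obtain the analogue of the theorem of \cite{Me,BMR}.

\begin{stat}{Corollary 1.11}
Two manifolds as in Theorem~1.8 are biholomorphic at $0$ if and only if they are formally equivalent. Every formal equivalence between them agrees to any prescribed order with a biholomorphic one.
\end{stat}

\subsection*{1.12. The normal forms of Moser and of Huang and Yin}
The two questions of \S1.4 have opposite answers. The first needs no hypothesis on $s$ or $n$.

\begin{stat}{Theorem 1.13}
Every real-analytic $n$-manifold in $\C^n$ is biholomorphic, at a complex tangent of Bishop invariant zero, to
\[
\Im x=\Im w=0,\qquad u=|z|^2+2\Re\varphi(z,x),
\]
where $\varphi$ is convergent, $\varphi=O(z^2)$, and $\varphi(z,0)$ has order $s$. In particular, every real-analytic surface with $\gamma=0$ has a convergent Moser form {\rm(1.5)}.
\end{stat}

\begin{stat}{Theorem 1.14}
Let $\mathfrak X$ be the affine Banach space of series $\varphi=z^3+\sum_{j\geq4}\varphi_jz^j$ with $\sum|\varphi_j|<\infty$. For all $\varphi$ outside a meagre subset of $\mathfrak X$, the Huang--Yin normal form of the surface $w=|z|^2+2\Re\varphi(z)$ diverges.
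\end{stat}

We prove divergence only for $s=3$, which is the generic value.

\subsection*{1.15. Infinite Moser invariant}
By \cite{Mo,MW,HY}, formally equivalent surfaces in $\C^2$ are biholomorphic at every elliptic point. This fails in every higher dimension, so the hypothesis $s<\infty$ in Corollary~1.11 cannot be dropped.

\begin{stat}{Theorem 1.16}
For every $n\geq3$ there are two real-analytic $n$-manifolds in $\C^n$, with $\gamma=0$ and $s=\infty$ at the origin, which are formally equivalent but not biholomorphic there.
\end{stat}

\subsection*{1.17. Method}
The complexification of $M$ is a family of curves in the $(z,\zeta)$-plane that degenerates to a node. Such a curve has two ends. At the end $|z|=1$ the coordinate $\zeta$ is small, and conversely. We write the mapping equation only on the two boundary circles. There the unknown functions are composed only with small arguments, so no derivatives are lost and the ordinary implicit function theorem applies (Section~3).

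Three ideas come from earlier work. The role of the branch points of these curves was discovered by Huang and Yin \cite{HY}. The passage from linearized to generic divergence through polynomial families goes back to Ilyashenko \cite{Il} and P\'erez-Marco \cite{PM}. The series in Section~6 are a nonlinear variant of Gabrielov's example \cite{Ga}.

\section*{\S2. Preliminaries: families of plane curves}

\subsection*{2.1. Equivalences preserve the family}
We write $\zeta$ for the complexification of $\bar z$, and $p=(x,u)$. A bar on a power series conjugates its coefficients. The manifold (1.3) determines the family of curves
\[
\rho(z,\zeta,p):=q(z,\zeta,x)-u=0.
\]
Solving (1.9) for $u$ puts $M_a$ in the form (1.3), with Moser invariant $s$.

\begin{stat}{Lemma 2.2}
Every formal equivalence between two manifolds $M$, $M'$ of the form {\rm(1.3)} is of the form $(z,p)\mapsto(F(z,p),\Phi(p))$, where $\Phi$ has real coefficients and
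\[
\rho'\big(F(z,p),\bar F(\zeta,p),\Phi(p)\big)=\mu(z,\zeta,p)\,\rho(z,\zeta,p),\qquad\mu(0)\neq0.\tag{2.3}
\]
In particular, $M$ and $M'$ have the same Moser invariant.
\end{stat}

\begin{proof}
Each of the last $n-1$ components $G$ of the equivalence is real on $M$, so that $G(z,x,q)=\bar G(\zeta,x,q)$. Give $z,\zeta,x$ weight $1$ and $u$ weight $2$. The part $G_m$ of lowest weight satisfies
\[
G_m(z,x,z\zeta)=\bar G_m(\zeta,x,z\zeta).
\]
Comparison of monomials shows that $G_m$ is independent of $z$ and has real coefficients. Subtracting $G_m$ and repeating, we obtain the same conclusion for $G$. The remaining equation of $M'$ gives (2.3). The last assertion follows by setting $\zeta=0$ and $p=0$.
\end{proof}

\subsection*{2.4. Rigidity of the model family}
For $s\geq3$, real $v$ and complex $a=(a_2,\dots,a_{s-1})$, put
\[
\rho_{v,a}(z,\zeta)=z\zeta+z^s+\zeta^s+\sum_{j=2}^{s-1}(a_jz^j+\bar a_j\zeta^j)-v.\tag{2.5}
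\]

\begin{stat}{Lemma 2.6}
Let $v,a,v',a'$ be formal series in $p$ vanishing at $0$, with $v,v'$ real. Let $F(z,p)$ be a formal series with $F(0)=0$ and $F_z(0)\neq0$. Assume that $\rho_{v',a'}(F,\bar F)=\mu\,\rho_{v,a}$ for some formal series $\mu$. Then
\[
F=\omega z\ \text{ with }\ \omega^s=1,\qquad v=v',\qquad a_j=\omega^ja_j'.
\]
\end{stat}

\begin{proof}
The curve $\rho_{0,0}=0$ has exactly one branch tangent to the $z$-axis, namely $\zeta=\beta(z)=-z^{s-1}+\cdots$. At $p=0$ we therefore have $\bar F(\beta(z))=\beta(F(z))$. The leading terms show that $\omega=F_z(0)$ satisfies $\bar\omega=\omega^{s-1}$, hence $|\omega|=1$ and $\omega^s=1$. After a rotation we may assume $\omega=1$.

Suppose that $F(z,0)-z$ has finite order $m\geq2$. Then $\bar F(\beta)-\beta$ has order $(s-1)m$, while $\beta(F)-\beta$ has order $s-2+m$. These numbers differ by $(s-2)(m-1)>0$. Hence $F(z,0)=z$.

Suppose now that $F-z$, $a'-a$ and $v'-v$ are $O(|p|^k)$ for some $k\geq1$. Then so is $\mu-1$. Let $f(z)$, $\alpha$ and $\nu$ be their coefficients at a monomial in $p$ of degree $k$. Taking this coefficient in the hypothesis and substituting $\zeta=\beta(z)$, we get
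\[
\big((s-1)z^{s-1}+\cdots\big)f(z)+(z+\cdots)\bar f(\beta(z))+\sum_{j=2}^{s-1}\big(\alpha_jz^j+\bar\alpha_j\beta(z)^j\big)=\nu.
\]
The terms of degree $0$ and $1$ give $\nu=0$ and $f(0)=0$. The terms of degree $2,\dots,s-1$ then give $\alpha=0$. The term of degree $s$ gives $(s-1)f'(0)=\overline{f'(0)}$, so $f'(0)=0$. If $f$ had finite order $m\geq2$, the two remaining summands would have different orders, $s-1+m$ and $1+(s-1)m$. Hence $f=0$, and the lemma follows by induction on $k$.
\end{proof}

\section*{\S3. Boundary equations for a curve close to a node}

\subsection*{3.1. Preliminary}
Let $\B$ be either $\C$ or the Banach algebra of series $\sum_{k\geq0}b_k\tau^k$ with norm $\sum|b_k|$. We use three Banach spaces of series with coefficients in $\B$:
\begin{itemize}
\item the algebra $\cW$ of series $\sum_{k\in\mathbb Z}c_kz^k$ with $\sum\|c_k\|<\infty$;
\item its subalgebra $\cA$ of series without negative powers of $z$;
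\item the space $\cR$ of series $\sum_{k,l\geq0}R_{kl}z^k\zeta^l$ with $\sum2^{k+l}\|R_{kl}\|<\infty$.
\end{itemize}
Starred letters denote unknowns independent of the unstarred ones. Starred series are written in the variable $\zeta$.

Given $\eps\in\C$ and $R\in\cR$, we want to map the curve
\[
z\zeta=\eps\big(v-\varphi(z)-\varphi^*(\zeta)\big)\tag{3.2}
\]
into the curve $z\zeta=\eps R(z,\zeta)$ by
\[
F(z)=\eps c+zf(z),\qquad F^*(\zeta)=\eps c^*+\zeta f^*(\zeta).
\]
Here $v,c,c^*\in\B$ and $\varphi,\varphi^*\in z\cA$ have norm less than $2$, and $f,f^*\in\cA$ have norm less than $3/2$. The number $|\eps|$ is smaller than a suitable absolute constant.

By the contraction principle there is a unique $\eta\in\cW$ with $\|\eta\|<7$ such that
\[
z\eta=v-\varphi(z)-\varphi^*(\eps\eta).
\]
It depends holomorphically on the data. Put
\[
\cE=F(z)\big(c^*+\eta f^*(\eps\eta)\big)-R\big(F(z),F^*(\eps\eta)\big)\in\cW.\tag{3.3}
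\]
The series $\varphi^*$ and $f^*$ are evaluated at an element of norm less than $1/2$, and $R$ is evaluated at elements of norm less than $2$. Hence $\cE$ is a holomorphic function of all the data, including at $\eps=0$. There it equals
\[
\cE|_{\eps=0}=c^*zf(z)+f^*(0)f(z)\big(v-\varphi(z)\big)-R(zf(z),0).\tag{3.4}
\]

Define $\cE^*$ by exchanging $z$ with $\zeta$, the starred with the unstarred unknowns, and the two arguments of $R$. Let $\Pi$ be the projection onto the strictly positive powers, and let a subscript $0$ denote the constant Laurent coefficient. The {\sl boundary equations} are
\[
\cT:=\big(\Pi\cE,\ \Pi\cE^*,\ \cE_0+\cE_0^*\big)=0.
\]

\begin{stat}{Lemma 3.5}
If $\eps\neq0$ and $\cT=0$, then $FF^*-\eps R(F,F^*)$ vanishes on the part $C$ of the curve {\rm(3.2)} that lies in the closed unit bidisc.
\end{stat}

\begin{proof}
By fixing $\tau$ with $|\tau|\leq1$ we may assume $\B=\C$. For $1/2\leq|z|\leq1$, Rouch\'e's theorem shows that (3.2) has exactly one root $\zeta$ in the closed unit disc. This root is $O(\eps)$, and it equals $\eps\eta(z)$ when $|z|=1$. The same holds with $z$ and $\zeta$ exchanged. Thus the boundary of $C$ consists of two disjoint circles. Near them, $C$ is a graph over an annulus in the $z$-plane and in the $\zeta$-plane, respectively.

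The set $C$ is connected. Indeed, every component meets the boundary of the bidisc. Suppose the two circles lie in different components. The first component is then proper and one-sheeted over the $z$-disc. So it is the graph of a holomorphic function of $z$, which is $O(\eps)$ by the maximum principle. Likewise the second is the graph of a function of $\zeta$ which is $O(\eps)$. Two such graphs intersect, a contradiction.

Attach the discs $\{1\leq|z|\leq\infty\}$ and $\{1\leq|\zeta|\leq\infty\}$ to $C$ along the two circles. This gives a compact connected complex curve, possibly singular. The function $h=\eps^{-1}FF^*-R(F,F^*)$ restricts to $\cE$ and $\cE^*$ on the two circles. Since $\Pi\cE=\Pi\cE^*=0$, it extends holomorphically to the attached discs, and by Morera's theorem it is holomorphic across the circles. Hence $h$ is constant. The constant equals both $\cE_0$ and $\cE_0^*$, so it is zero.
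\end{proof}

\subsection*{3.6. Two solutions of the boundary equations}
In the next two propositions, uniqueness means uniqueness in a fixed neighbourhood of the indicated solution.

\begin{stat}{Proposition 3.7}
Let $\B=\C$ and $s\geq3$, and take $\varphi$, $\varphi^*$ of the form
\[
\varphi=z^s+\sum_{j=2}^{s-1}a_jz^j,\qquad\varphi^*=\zeta^s+\sum_{j=2}^{s-1}a_j^*\zeta^j.
\]
For $(\eps,R)$ near $(0,-z^s-\zeta^s)$, the equation $\cT=0$ has a unique solution with $f,f^*$ near $1$ and $v,c,c^*,a,a^*$ near $0$. It depends holomorphically on $(\eps,R)$. If $R$ lies in the ideal $(z^s,\zeta^s)$, then $v,c,c^*,a,a^*$ all vanish.
\end{stat}

\begin{proof}
Write $f=1+g$ and $f^*=1+g^*$. By (3.4), $\cE$ vanishes at the base point, and its differential with respect to the unknowns is
\[
v+c^*z-\sum_{j=2}^{s-1}a_jz^j+z^s\big((s-1)g-g^*(0)\big).
\]
The formula for $\cE^*$ is symmetric. Since $(s-1)^2\neq1$, the differential of $\cT$ is an isomorphism onto $z\cA\times z\cA\times\C$. The implicit function theorem gives the first two assertions.

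If $v,c,c^*,a,a^*$ vanish, then $\eta\in z^{s-1}\cA$. For $R\in(z^s,\zeta^s)$ it follows that $\cE,\cE^*\in z^s\cA$. The differential with respect to $(g,g^*)$ is an isomorphism onto $z^s\cA\times z^s\cA$. So the equation can be solved with $(g,g^*)$ alone, and uniqueness gives the last assertion.
\end{proof}

\begin{stat}{Proposition 3.8}
Let $\B$ be the algebra of series in $\tau$. Consider those $R\in\cR$ for which $R|_{\tau=0}$ vanishes to order at least two at $z=\zeta=0$. Impose the conditions
\[
v=\tau,\qquad c=c^*=0,\qquad f(0)=f^*(0),
\]
and require $\varphi,\varphi^*\in z^2\cA$ to be independent of $\tau$. For $(\eps,R)$ near $(0,\tau)$, the equation $\cT=0$ has a unique such solution with $f,f^*$ near $1$ and $\varphi,\varphi^*$ near $0$. It depends holomorphically on $(\eps,R)$.
\end{stat}

\begin{proof}
At $\tau=0$ we have $\eta\in z\cA$, and therefore $\cE,\cE^*\in z^2\cA$. Thus $\cT$ takes its values in the closed subspace of triples $(e,e^*,e_0)\in z\cA\times z\cA\times\B$ whose terms of degree at most one in $z$ and $\zeta$ are divisible by $\tau$.

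Write $f=1+g$ and $f^*=1+g^*$. By (3.4), $\cT$ vanishes at the base point, and its differential there is
\[
\big(\tau(g-g(0))-\varphi,\ \ \tau(g^*-g^*(0))-\varphi^*,\ \ 4\tau g(0)\big).
\]
This is an isomorphism onto that subspace. Its inverse is given by
\[
\varphi=-e|_{\tau=0},\qquad g=\frac{e-e|_{\tau=0}}{\tau}+\frac{e_0}{4\tau},
\]
and by the symmetric formulas. The implicit function theorem applies.
\end{proof}

\subsection*{3.9. Summary}
We record how these solutions are used.

{\sl Symmetries.} The boundary equations are preserved when all coefficients are conjugated, and when the two sides are exchanged. Suppose that $\eps$ is real and $\bar R(\zeta,z)=R(z,\zeta)$. By uniqueness, $v$ is real and the starred unknowns are the conjugates of the unstarred ones. If moreover $R$ has real coefficients, then so does the solution.

{\sl Identities between germs.} Let $(\eps,R)$ depend holomorphically on parameters near $0$, with $\eps\not\equiv0$. In Proposition~3.8 we count $\tau$ among the parameters. Suppose that, when the parameters vanish, $F(0)=F^*(0)=0$ and the equations of both curves begin with a nondegenerate quadratic form in $(z,\zeta)$. Then
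\[
FF^*-\eps R(F,F^*)=\mu\cdot\big(z\zeta-\eps(v-\varphi(z)-\varphi^*(\zeta))\big)\tag{3.10}
\]
for a convergent unit $\mu$.

Indeed, the last factor in (3.10) is a reduced germ, and no component of its zero set is contained in $\{\eps=0\}$. By Lemma~3.5 it divides the left side. Comparison of the quadratic terms in $(z,\zeta)$ shows that $\mu(0)\neq0$.

\section*{\S4. Convergence of normal forms}

\subsection*{4.1. Proof of Theorem 1.8}
Start from (1.3). Put $A(z,x)=q(z,0,x)$ and write
\[
q=z\zeta\,U(z,\zeta,x)+A(z,x)+\bar A(\zeta,x),\qquad U(0)=1.
\]
After the change $(z,u)\mapsto(\lambda z,|\lambda|^2u)$ with a suitable $\lambda\in\C\setminus\{0\}$, we have $A(z,0)=z^s+O(z^{s+1})$.

For small $\delta>0$, replace $(z,\zeta,u)$ by $(\delta z,\delta\zeta,\delta^s\tau)$, where $\tau$ is a scalar parameter. The family of curves becomes $z\zeta=\eps R$, with
\[
\eps=\delta^{s-2},\qquad R=\frac{\tau-\delta^{-s}A(\delta z,x)-\delta^{-s}\bar A(\delta\zeta,x)}{U(\delta z,\delta\zeta,x)}.
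\]
At $(x,\tau)=0$, the series $R$ lies in the ideal $(z^s,\zeta^s)$ and tends to $-z^s-\zeta^s$ in $\cR$ as $\delta\to0$. Fix a small $\delta$. Then Proposition~3.7 applies for all small $(x,\tau)$, and $v,c,c^*,a,a^*$ vanish at $(x,\tau)=0$.

Apply \S3.9 and undo the scaling in both curves. This gives convergent series $F(z,p)$, $v(p)$, $a(p)$ vanishing at $0$, with $v$ real and $F_z(0)\neq0$, such that
\[
\rho(F,\bar F,p)=\mu\,\rho_{v(p),a(p)}(z,\zeta),\qquad\mu(0)\neq0.
\]
Differentiating with respect to $u$ at the origin gives $\mu(0)v_u(0)=1$. So $(x,u)\mapsto(x,v(x,u))$ is a change of coordinates with real coefficients. In the new coordinates, $(z,p)\mapsto(F(z,p),p)$ maps a manifold of the form (1.9) onto $M$. This proves (i).

By Lemma~2.2, a formal equivalence from $M_a$ to $M_{a'}$ has the form $(F,X,U)$, with $X,U$ real series in $p$, and it satisfies
\[
\rho_{U,\,a'(X,U)}(F,\bar F)=\mu\,\rho_{u,\,a}.
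\]
Lemma~2.6 gives $F=\omega z$, $U=u$ and (1.10). The converse is immediate. \qed

\subsection*{4.2. Proof of Corollary 1.11}
By Lemma~2.2 and Theorem~1.8(i), we may assume that the manifolds are $M_a$ and $M_{a'}$ with the same $s$. For fixed $\omega$, the real and imaginary parts of (1.10) form a system of real-analytic equations in $(x,u,X)$.

Artin's theorem \cite{Ar} states that a formal solution of such a system, vanishing at $0$, agrees to any prescribed order with a convergent solution. If the order is at least one, the resulting map $(\omega z,X,w)$ is invertible. By Theorem~1.8(ii) it is an equivalence. \qed

\subsection*{4.3. Proof of Theorem 1.13}
Write $q=z\zeta+E(z,\zeta,x)$ in (1.3). Fix a small $\eps>0$, and replace $(z,\zeta,u)$ by $(\delta z,\delta\zeta,\eps\delta^2\tau)$. The family becomes $z\zeta=\eps R$, with
\[
R=\tau-\frac{E(\delta z,\delta\zeta,x)}{\eps\delta^2}.
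\]
Here $E$ vanishes to second order at $z=\zeta=0$, and to third order if also $x=0$. If we choose first $\delta$ and then $x$ small, Proposition~3.8 applies.

We obtain convergent series $F(z,x,\tau)$ and $\varphi(z,x)$, and $\varphi$ does not depend on $\tau$. By (3.10), the map $(z,x,\tau)\mapsto(F,x,\tau)$ takes the manifold
\[
\eps\tau=|z|^2+2\eps\Re\varphi(z,x)
\]
onto the rescaled $M$. This is the required form. Setting $\zeta=x=\tau=0$ in (3.10) shows that $\varphi(z,0)$ has order $s$. For $n=2$ and $s<\infty$, a linear change makes its leading coefficient equal to $1$. \qed

\section*{\S5. Divergence of the Huang--Yin normal form}

\subsection*{5.1. Polynomial invariants}
In this section $n=2$ and $s=3$, and we write $a$ for $a_2$. The letter $\varphi=z^3+\sum_{j\geq4}\varphi_jz^j$ now denotes the series that defines the given surface
\[
S_\varphi:\quad w=|z|^2+2\Re\varphi(z).
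\]

Apply Proposition~3.7 to $R=\tau-\varphi(z)-\varphi^*(\zeta)$, with $\tau$ a scalar and $(\eps,\tau,\varphi,\varphi^*)$ near $(0,0,z^3,\zeta^3)$. The functions $v$ and $a$ vanish at $\tau=0$, and $\partial_\tau v=1$ at the base point. We may therefore write
\[
a=\sum_{k\geq1}A_k(\eps,\varphi,\varphi^*)\,v^k.
\]

For $|\lambda|=1$, the substitution $(z,\zeta)\mapsto(\lambda z,\lambda\zeta)$ preserves the boundary equations if we transform the data by
\[
(\eps,\varphi_j,\varphi_j^*,\tau,v,a)\mapsto(\lambda\eps,\lambda^{j-3}\varphi_j,\lambda^{j-3}\varphi_j^*,\lambda^{-3}\tau,\lambda^{-3}v,\lambda^{-1}a).
\]
Give $\eps$ weight $1$ and $\varphi_j,\varphi_j^*$ weight $j-3$. By uniqueness, $A_k$ is homogeneous of weight $3k-1$. Since all weights are positive, {\it $A_k$ is a polynomial}.

Scaling by a small real $\lambda$, as in \S4.1, shows that for every convergent $\varphi$ the surface $S_\varphi$ has the normal form (1.9) with
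\[
a(u)=\sum_{k\geq1}A_k(1,\varphi,\bar\varphi)\,u^k.\tag{5.2}
\]
The symmetry $(z,\zeta)\mapsto(\omega z,\omega^{-1}\zeta)$, $\omega^3=1$, shows in the same way that replacing $\varphi(z)$ by $\varphi(\omega z)$ multiplies (5.2) by $\omega^2$.

\subsection*{5.3. The linearized equation at $\eps=0$}
At $\eps=0$, formula (3.4) shows that $\cE$ has no negative powers and that $\cE_0=\cE_0^*$. Hence $\cT=0$ implies $\cE=0$. Let $G$ be the inverse of $F$ with respect to $z$, and put $\kappa=f^*(0)$. The equation $\cE=0$ then reads
\[
\frac{\tau-\varphi(z)}{z}=c^*+\kappa\,\theta(G(z,\tau)),\qquad\theta(z)=\frac vz-z^2-az.
\]

Put $\psi=\varphi-z\varphi'$. On the curve $\tau=\psi(z)$, the left side equals $-\varphi'(z)$ and its $z$-derivative vanishes. So $\theta'(G)=0$ there.

Now vary $\varphi$ in a direction $E$, and $\varphi^*$ in any direction. Denote the resulting derivatives at fixed $\tau$ by dots. Differentiating and then setting $\tau=\psi(z)$, we obtain
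\[
E(z)=z\,\alpha(\psi)+z\varphi'(z)\,\beta(\psi)-\kappa\frac zG\,\dot v+\kappa zG\,\dot a,\tag{5.4}
\]
where $\alpha=-\dot c^*+c^*\dot\kappa/\kappa$ and $\beta=\dot\kappa/\kappa$ are series in $\tau$.

Take first $\varphi=z^3$ and $\varphi^*=\zeta^3$. Then $\psi=-2z^3$, $G=z$, $\kappa=1$, $v=\tau$ and $a=0$. In (5.4), the terms whose exponent is congruent to $2$ modulo $3$ are exactly $z^2\dot a(-2z^3)$. Together with the homogeneity of $A_k$, this gives
\[
A_k=(-1/2)^k\varphi_{3k+2}+\text{a polynomial in $\eps$ and in $\varphi_j,\varphi_j^*$ with $j<3k+2$}.\tag{5.5}\]

\subsection*{5.6. Consequences of convergence}
By (5.5), for real $\eps$ and any $\varphi$ there is a unique formal series
\[
N=z^3+\sum_{k\geq1}N_k(\eps,\varphi)\,z^{3k+2}\quad\text{with}\quad A_k(\eps,N,\bar N)=A_k(\eps,\varphi,\bar\varphi)\ \text{ for all }k.
\]
Each $N_k$ is a polynomial in $\eps,\varphi_j,\bar\varphi_j$. It is homogeneous of weight $3k-1$, so its degree is less than $3k$.

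Suppose that the Huang--Yin normal form $N'$ of $S_\varphi$ converges. By Theorem~1.8(ii), the series (5.2) for $N'$ and for $\varphi$ differ by a cube root of unity. After a rotation of $N'$ they agree, and then $N'=N(1,\varphi)$.

Assume, contrary to Theorem~1.14, that this happens on a non-meagre subset of $\mathfrak X$. By Baire's theorem there are a constant $C$ and a ball in $\mathfrak X$ on which $|N_k(1,\varphi)|\leq C^k$ for all $k$. Chebyshev's inequality for polynomials of degree at most $3k$, applied on real lines, extends this estimate to any bounded subset of $\mathfrak X$, with a larger $C$.

From now on fix $\varphi=z^3+bz^5$, with $b>0$ small enough for \S5.3 to apply. By homogeneity,
\[
|N_k(\eps,\varphi+itz^m)|\leq C^k\qquad(1\leq\eps\leq2,\ -1\leq t\leq1,\ m\geq6).
\]
So all the coefficients of this polynomial in $(\eps,t)$ are bounded by $C^k$, again after increasing $C$.

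For $m\in\{6,9,12,\dots\}$ put
\[
H_m(z)=\partial_tN(0,\varphi+itz^m)\big|_{t=0},\qquad \Im H_m=\sum_{d\equiv2\ (3)}h_d(m)\,z^{m+d},
\]
where the imaginary part is taken coefficient by coefficient. We have shown that
\[
|h_d(m)|\leq C^{\,m+d}.\tag{5.7}
\]

\subsection*{5.8. A recursion}
We have $\psi=-2z^3(1+2bz^2)$. Hence there is an odd series
\[
\chi(r)=r+\nu r^3+\cdots,\qquad\nu=-2b/3\neq0,\qquad\text{with}\quad\psi(\chi(r))=-2r^3.
\]
Put $\omega=e^{2\pi i/3}$ and $V=\varphi'\circ\chi=3r^2+\cdots$, and define
\[
W(r)=\frac{V(\omega r)-V(\omega^2r)}{3(\omega^2-\omega)\chi(r)}=r+O(r^3),\qquad L(E)=\frac13\sum_{j=0}^2W(\omega^jr)\,E(\chi(\omega^jr)).
\]
The series $W$ is odd, and $L(E)$ is the part of $W\cdot(E\circ\chi)$ whose exponents are divisible by $3$. With $V_j=V(\omega^jr)$, indices taken modulo $3$, we have
\[
\sum_j(V_{j+1}-V_{j+2})=0,\qquad\sum_jV_j(V_{j+1}-V_{j+2})=0.
\]
So $L$ annihilates every series of the form $z\,\alpha(\psi)+z\varphi'\beta(\psi)$.

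Consider a variation $(E,\bar E)$ of $(\varphi,\bar\varphi)$. By \S3.9, the series $\kappa$, $G$, $v$, $a$ and $\dot v$ have real coefficients. Therefore $\Im\dot a=\sum_k(\Im\dot A_k)v^k$. If $\dot A_k=0$ for $k\leq K$, the imaginary part of (5.4) gives $L(\Im E)=O(r^{3K})$.

Since $N(0,\varphi)=\varphi$, the definition of $N$ shows that $\dot A_k=0$ for all $k$ in the formal direction $iz^m-H_m$. Applying the previous paragraph to the polynomial truncations of this series, we conclude that
\[
L(z^m-\Im H_m)=0.
\]

Write $W\chi^m=r^{m+1}\sum_{l\geq0}p_l(m)r^{2l}$. Since $\log(\chi/r)=\nu r^2+O(r^4)$, each $p_l$ is a polynomial in $m$ of degree $l$ with leading coefficient $\nu^l/l!$. In particular $p_0=1$.

The equation $L(z^m-\Im H_m)=0$ shows by induction that $h_d=0$ when $d$ is odd or negative. Its remaining coefficients give, for $l\equiv1\pmod 3$,
\[
p_l(m)=\sum_{\substack{k\leq l\\ k\equiv1\ (3)}}h_{2k}(m)\,p_{l-k}(m+2k).\tag{5.9}
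\]

\subsection*{5.10. End of the proof of Theorem 1.14}
By (5.9) and induction, $h_{2l}(m)$ is a polynomial in $m$ of degree at most $l$. Let $\hat h_l$ be its coefficient of $m^l$, and put
\[
e_j(\xi)=\sum_{l\equiv j\ (3)}\frac{\xi^l}{l!}.
\]
The leading terms of (5.9) give
\[
e_1(\nu\xi)=e_0(\nu\xi)\sum_{l\equiv1\ (3)}\hat h_l\,\xi^l.
\]

Take the $l$-th finite difference of $h_{2l}$ at the points $m=6,9,\dots,6+3l$. By (5.7),
\[
3^l\,l!\,|\hat h_l|\leq2^lC^{\,6+5l}.
\]
Hence $\sum\hat h_l\xi^l$ is entire, and every zero of $e_0$ is a zero of $e_1$.

As a function of $\xi^3$, the function $e_0$ is nonconstant and entire of order $1/3$, so it has a zero $\xi$. If also $e_1(\xi)=0$, then
\[
\exp(\omega^j\xi)=\omega^{2j}e_2(\xi),\qquad j=0,1,2.
\]
These three numbers have the same modulus, and their product is $1$. So $\Re(\omega^j\xi)=0$ for all $j$, which forces $\xi=0$. This contradicts $e_0(0)=1$. \qed

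\section*{\S6. Formal equivalence without holomorphic equivalence}

\subsection*{6.1. Construction}
We prove Theorem~1.16. Take first $n=3$, so that $x$ is a single variable. Throughout this section $u=x\tau$, and all series have real coefficients.

Let $\beta(x)=\sum_{k\geq1}k!\,x^k$, a divergent series, and write $e^{j\beta(x)}=\sum_{k\geq0}c_{jk}x^k$. Choose numbers $0<g_j\leq1/j!$ such that $g_j|c_{jk}|\leq1$ for all $k<j$. Put
\[
g(\tau)=\sum_{j\geq1}g_j\tau^j,\qquad b(x,\tau)=\sum_{j>k\geq0}g_jc_{jk}\,x^k\tau^j,
\]
and define $\alpha$ by
\[
3\alpha(x,u)=-\beta(x)-\sum_{1\leq j\leq k}g_jc_{jk}\,x^{k-j}u^j.
\]
The function $g$ is entire and is not a polynomial. The series $b$ converges and satisfies $b(0,\tau)=g(\tau)$. The series $\alpha$ is a formal series in $(x,u)$ without constant term. By construction,
\[
3\alpha+\beta+g(\tau e^\beta)=b(x,\tau).\tag{6.2}
\]

Put $V_0=\tau e^{g(\tau)}$ and $V_1=\tau e^{b(x,\tau)}$, and consider the two families
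\[
z\zeta=x\,(V_i-z^3-\zeta^3),\qquad i=0,1.
\]
Replace $(z,\zeta,\tau)$ by $(\delta z,\delta\zeta,\delta^2\tau)$ with $\delta$ small. The families then have the form $z\zeta=\eps R$, with $\eps=x$ and $R$ close to $\tau$. Apply Proposition~3.8 and \S3.9, and undo the scaling. We obtain convergent series $F_i(z,x,\tau)$ and $\varphi_i(z,x)=O(z^2)$, with $F_i|_{z=0}=0$ and $\partial_zF_i(0)\neq0$, such that
\[
F_i(z)F_i(\zeta)-x\big(V_i-F_i(z)^3-F_i(\zeta)^3\big)=\text{unit}\cdot\rho_i,\tag{6.3}
\]
where
\[
\rho_i=z\zeta+x\varphi_i(z,x)+x\varphi_i(\zeta,x)-u.
\]
At $x=0$ the data for $i=0$ and $i=1$ coincide. So $F_0=F_1$ there, and $\varphi_0(z,0)=\varphi_1(z,0)=:\varphi(z)$.

The manifolds of Theorem~1.16 are
\[
M_i:\quad\Im x=\Im w=0,\qquad u=|z|^2+2x\Re\varphi_i(z,x),\tag{6.4}
\]
multiplied by $\R^{n-3}$ when $n>3$. They have $\gamma=0$ and $s=\infty$ at the origin.

\subsection*{6.5. The manifolds are formally equivalent}
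Put $X=xe^\alpha$, $T=\tau e^\beta$ and $U=XT=ue^{\alpha+\beta}$. The series $X$ and $U$ are formal series in $(x,u)$. By (6.2), $e^{3\alpha}V_0(T)=V_1(x,\tau)$. Define $G(z,x,\tau)$ by
\[
F_0(G,X,T)=e^{-\alpha}F_1(z,x,\tau).
\]
Then $G=z+\sum_{m\geq1}x^mG_m(z,\tau)$ with $G_m(0,\tau)=0$. Combining the two identities (6.3), we get
\[
G(z)G(\zeta)+X\varphi_0(G(z),X)+X\varphi_0(G(\zeta),X)-U=\text{unit}\cdot\rho_1\tag{6.6}
\]
in $\R[[z,\zeta,x,\tau]]$.

We claim that $G$ is a series in $(z,x,u)$. Equivalently, each $G_m$ is a polynomial in $\tau$ of degree at most $m$.

Let $K=\R[[z,\tau]][1/z]$. Let $\mathcal F\subset K[[x]]$ be the subring of series whose coefficient of $x^m$ is a polynomial in $\tau$ of degree at most $m$, for every $m$. Solving $\rho_1=0$ by iteration gives
\[
\zeta=x\,\frac{\tau-\varphi(z)}z+O(x^2)\in\mathcal F.
\]
Substitute this series in (6.6), so that the right side vanishes.

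Assume the claim for $G_1,\dots,G_{m-1}$. If $G$ is replaced by $z+\sum_{l<m}x^lG_l$, the left side of (6.6) lies in $\mathcal F$. Comparing the coefficients of $x^{m+1}$, we find that
\[
\big(\tau-\varphi(z)+z\varphi'(z)\big)\frac{G_m(z,\tau)}z+\big(\tau-\varphi(z)\big)\,\partial_zG_m(0,\tau)
\]
is a polynomial in $\tau$ of degree at most $m+1$. At $z=0$ this expression equals $2\tau\,\partial_zG_m(0,\tau)$, so $\partial_zG_m(0,\tau)$ has degree at most $m$. The first summand is then a polynomial in $\tau$ of degree at most $m+1$. By the uniqueness in Weierstrass division by $\tau-\varphi+z\varphi'$, the quotient $G_m/z$ is a polynomial of degree at most $m$. This proves the claim.

The left side of (6.6) is thus a series in $(z,\zeta,x,u)$. Divide it by $\rho_1$ with respect to $u$. The remainder $\Lambda(z,\zeta,x)$ vanishes when the above series is substituted for $\zeta$. Its homogeneous part of lowest degree in $(\zeta,x)$ then gives a polynomial relation for $(\tau-\varphi(z))/z$ with coefficients in $\R[[z]]$. No nontrivial relation of this kind exists, so $\Lambda=0$.

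Hence $(G,X,U)$ is a formal equivalence from $M_1$ to $M_0$. For $n>3$, take its product with the identity.

\subsection*{6.7. The manifolds are not biholomorphic}
Denote the additional $n-3$ coordinates by $y$. The complex tangents of $M_i$ are the points where $z=u=0$. Near such a point with $x\neq0$, we can use $Z=xF_i(z,x,u/x)$ as a coordinate. By (6.3), the equation of $M_i$ becomes
\[
|Z|^2+2\Re Z^3=v_i(x,u),\qquad v_i(x,u):=x^3V_i(x,u/x).
\]
This is the model (2.5) with $s=3$ and $a=0$. So the Moser invariant is $3$ at the complex tangents with $x\neq0$, and it is infinite at those with $x=0$.

Suppose that there is a biholomorphism from $(M_1,0)$ to $(M_0,0)$. By Lemma~2.2 it induces a real-analytic change of the variables $(x,y,u)$, which we now write $(X,Y,U)$. It preserves the sets $\{u=0\}$ and $\{x=u=0\}$. Hence
\[
U=uB,\qquad X=xA+uA',
\]
where $A,A',B$ are convergent and $A(0)B(0)\neq0$.

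Lemma~2.6, applied at the complex tangents with $x\neq0$, gives $v_0(X,U)=v_1(x,u)$ near those points. Set $y=0$, and put $D=X/x=A+\tau A'$. Both $B$ and $D$ are convergent series in $(x,\tau)$, and they satisfy
\[
D^2B\,\exp g(\tau B/D)=\exp b(x,\tau).\tag{6.8}
\]
This identity holds on a nonempty open set near $0$, and therefore as an identity of series. By (6.2), the pair $(D,B)=(e^\alpha,e^{\alpha+\beta})$ also solves (6.8). We show that the two solutions coincide.

At $x=0$ we have $B=B(0)$ and $D=A(0)+\tau A'(0)$, and the right side of (6.8) is the entire function $e^{g(\tau)}$. If $A'(0)\neq0$, the left side has an essential singularity at $\tau=-A(0)/A'(0)$. So $A'(0)=0$. The terms of degree $0$ and $1$ in $\tau$ give $A(0)^2B(0)=1$ and $B(0)=A(0)$. Thus $D=B=1$ at $x=0$, and the same is true of the formal solution.

Suppose that the two solutions first differ at the order $x^k$, $k\geq1$. Let $x^kP(\tau)$ and $x^kQ(\tau)$ be the leading terms of the differences in $D$ and in $B$. Since $u=x\tau$, both $P$ and $Q$ are polynomials. Taking logarithms in (6.8) gives
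\[
2P+Q+\tau g'(\tau)\,(Q-P)=0.
\]
The function $g'$ is not rational, so $Q=P$, and then $P=0$. This is a contradiction, so the two solutions coincide.

It follows that $e^{\beta(x)}=B/D$ converges. This contradicts the choice of $\beta$, and Theorem~1.16 is proved. \qed

\end{document}
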